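\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sm}{\operatorname{smin}}

\title{Entropic Regularization and the Optimal Rate of Stochastic\\ Homogenization for Viscous Hamilton--Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Viscous Hamilton--Jacobi equations with a convex Hamiltonian homogenize in stationary ergodic media, but the optimal speed of this convergence has remained open. One obstacle is that viscosity destroys the Hopf--Lax formula. We restore this formula approximately by an entropic regularization of the minimum. First, we show that in any stationary medium, bounds on the fluctuations and on the gradient of solutions control the whole homogenization error. Second, we prove that this error is at most $\sqrt\eps$ times a power of $\log(1/\eps)$ in two settings: convex Hamiltonians of power growth with a finite range of dependence in time, and a class of time-independent Hamiltonians. The exponent $1/2$ is optimal in both classes.
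\end{abstract}

\section{Introduction}

Hamilton--Jacobi equations with random coefficients model interface growth and optimal control in disordered media; see \cite{BK} for their relation to the KPZ problem. When the Hamiltonian is convex, solutions behave deterministically on large scales. For first-order equations, the speed of this averaging can be estimated with tools from first-passage percolation \cite{ACS,GJTZ}, because every solution is a minimum of point-source solutions.

This representation fails for viscous equations, and their quantitative theory is less complete. We approach it with a device from optimal transport: entropic regularization, in the form developed by Azizian, Iutzeler and Malick \cite{AIM} for distributionally robust optimization.

\subsection{Viscous Hamilton--Jacobi equations in random media}

Given a random Hamiltonian $H(s,x,p)$, convex in $p$, and a Lipschitz function $g$, consider
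\begin{equation}\label{eq:HJ}
-\partial_s u^\eps-\eps\nu\Delta u^\eps+H\Big(\frac s\eps,\frac x\eps,Du^\eps\Big)=0\quad\text{in }[0,1)\times\R^d,\qquad u^\eps(1,\cdot)=g .
\end{equation}
We use the backward convention of control theory. Reversing time gives the usual Cauchy problem and leaves our assumptions unchanged.

In a stationary ergodic medium, $u^\eps$ converges as $\eps\to0$. This was proved in \cite{LS,KRV} for media that do not depend on time, and in \cite{KV,JST} for those that do. The limit solves $-\partial_s\bar u+\bar H(D\bar u)=0$ for a deterministic convex $\bar H$. It is therefore given by the Hopf--Lax formula $\bar u(s,\cdot)=\bar S_{1-s}g$, where $\bar S_0g=g$ and
\begin{equation}\label{eq:HL}
\bar S_tg(x)=\min_{y\in\R^d}\Big\{g(y)+t\bar L\Big(\frac{y-x}t\Big)\Big\},\qquad \bar L(v)=\sup_{p\in\R^d}\{-p\cdot v-\bar H(p)\}.
\end{equation}
We ask how large $u^\eps-\bar u$ can be when the medium has short-range dependence.

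\subsection{Contributions, related works, and outline}

We give two groups of results. First, we prove an approximate Hopf--Lax formula for viscous equations with a general convex Hamiltonian (Corollary~\ref{cor:HL}), and use it to reduce homogenization to fluctuation and gradient estimates (Theorem~\ref{th:general}). Second, we establish these estimates in two classes of media and obtain
\[
|u^\eps-\bar u|\le C\sqrt\eps\,|\log\eps|^C
\]
with high probability, simultaneously for all data with a given Lipschitz constant (Theorem~\ref{th:main}). The first class contains all convex Hamiltonians with growth $|p|^\gamma$, $\gamma>1$, and a finite range of dependence in time. The second consists of time-independent Hamiltonians comparable to $|p|^\gamma$, $1<\gamma\le2$, that are local functions of an independent noise.

Our starting point is that \eqref{eq:HL} is the value of a transport problem in which only the first marginal is fixed. For such problems, \cite{AIM} adds a Kullback--Leibler penalty, shows by duality that the pointwise extremum becomes a log-sum-exp, and bounds the resulting error by a block approximation adapted from \cite{CDPS}. We apply this regularization with a cost given by point-source solutions of the viscous equation. The regularized function is smooth and is almost a subsolution. On the time scale $t$, we take the regularization parameter of order $\sqrt t$, which balances this defect against the approximation error.

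Two works are closest to ours. In time-independent media, Armstrong and Cardaliaguet \cite{AC} obtained algebraic rates for viscous equations, with an exponent smaller than $1/2$. Their setting is broader than our second class: it allows degenerate random diffusions and general finite-range dependence. In time-dependent media, Guo, Jing, Tran and Zhang \cite{GJTZ} reached the exponent $1/2$, up to slowly varying factors, for first-order equations. We know of no rate for general viscous equations in such media. The Hamiltonian $|p|^2+F(s,x)$ is special, since the Hopf--Cole transform turns it into a directed polymer; see \cite{AZ} for rates in lattice polymer models. Sharp rates for periodic media are in \cite{QSTY,LTY}.

Several ingredients of our proofs come from earlier work. Exponential sums of point-source solutions were used to bound non-random errors in \cite{Ale93} and, for viscous equations, in \cite{AC}. The convexification step in Theorem~\ref{th:general} adapts an argument of Alexander \cite{Ale97}, and our concentration bound follows Kesten's martingale method \cite{Kes}. The energy decay in Lemma~\ref{lem:energy} is a hole-filling estimate, related to the H\"older estimates of \cite{CC}. Using homogenization to improve regularity goes back to \cite{AL}, and almost-Lipschitz bounds are also central in \cite{GJTZ}.

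The rest of this introduction fixes the framework. Section~\ref{sec:reg} treats the regularization and its consequences in general stationary media. Section~\ref{sec:rate} specializes to short-range dependence.

\subsection{Set-up, notation, and assumptions}

Fix $d\ge1$, $\gamma>1$, $\Lambda\ge1$ and $\nu\in(0,1]$, and set $r=\gamma/(\gamma-1)$. The constants $c,C>0$ depend only on $d,\gamma,\Lambda$ and may change from line to line. We write $B(x,\rho)$ for the closed ball and $B_\rho=B(0,\rho)$. The symbols $\PP,\EE$ refer to the medium. The following assumption is in force throughout.

\begin{assumption}\label{as:1}\hfill
\begin{enumerate}[label=(\roman*)]
\item $H(s,x,\cdot)$ is convex and $\Lambda^{-1}|p|^\gamma-\Lambda\le H(s,x,p)\le\Lambda(1+|p|^\gamma)$;
\item $|H(s,x,p)-H(s',x',p)|\le\Lambda(1+|p|^\gamma)(|s-s'|+|x-x'|)$;
\item the law of $H$ is invariant under translations of $(s,x)\in\R\times\R^d$.
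\end{enumerate}
\end{assumption}

Let $L(s,x,v)=\sup_p\{-p\cdot v-H(s,x,p)\}$. Any maximizer $p$ satisfies $|p|^\gamma\le C(1+|v|^r)$. Hence
\begin{equation}\label{eq:L}
\begin{gathered}
c|v|^r-C\le L(s,x,v)\le C(1+|v|^r),\\
|L(s,x,v)-L(s,x',v')|\le C(1+|v|^r+|v'|^r)(|x-x'|+|v-v'|).
\end{gathered}
\end{equation}
For a Lipschitz function $w$ and $s\le t$, define
\begin{equation}\label{eq:control}
S_{s,t}w(x)=\inf_\alpha\E\Big[\int_s^tL(u,X_u,\alpha_u)\,du+w(X_t)\Big],\qquad dX_u=\alpha_u\,du+\sqrt{2\nu}\,dW_u,\quad X_s=x .
\end{equation}
Here $W$ is a Brownian motion independent of the medium, $\E$ averages over $W$ only, and $\alpha$ is progressively measurable with $\E\int|\alpha|^r<\infty$. The cost is continuous in $\alpha\in L^r$. The infimum can thus be restricted to a fixed countable family of controls, and is a measurable function of the medium on $[s,t]$. The operator $S_{s,t}$ is monotone and concave, and it commutes with the addition of constants.

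We use the following standard facts \cite{FS,LSU,Ver}. They apply because $S_{s,t}w$ is Lipschitz, by Lemma~\ref{lem:basic}(iii) below, so that $H$ can be truncated for large $p$. We have $S_{s,t}=S_{s,s'}S_{s',t}$ for $s\le s'\le t$. The function $V(s,x)=S_{s,t}w(x)$ is continuous, is of class $C^{1,2}$ for $s<t$, and is the unique solution with bounded gradient of
\[
\cD V:=-\partial_sV-\nu\Delta V+H(s,x,DV)=0,\qquad V(t,\cdot)=w .
\]
The infimum in \eqref{eq:control} is attained by a bounded Markov feedback that minimizes $v\mapsto L(s,x,v)+v\cdot DV(s,x)$. We call the corresponding $X$ the optimal process.

Let $\cL(R,M)$ be the set of Lipschitz functions $w$ such that $w(y)-w(y')\le R|y-y'|+M$ for all $y,y'$. Such a $w$ is within $M$ of the $R$-Lipschitz function $\inf_y\{w(y)+R|\cdot-y|\}$. We always take $R\ge2$.

\begin{lemma}[A priori bounds and localization]\label{lem:basic}
Let $t\ge1$, $0\le s'-s\le t$ and $w\in\cL(R,M)$.
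\begin{enumerate}[label=(\roman*)]
\item $|S_{s,s'}w-w|\le M+CR^\gamma t$.
\item Any control whose cost is at most $S_{s,s'}w(x)+2$ satisfies
\[
\E\int_s^{s'}(1+|\alpha_u|^r)\,du\le C(M+R^\gamma t),\qquad \E\sup_u|X_u-x|^r\le Ct^r(M+R^\gamma).
\]
\item If $M=0$, then $S_{s,s'}w$ is $CR^\gamma t$-Lipschitz.
\item There is a constant $C_0$ with the following property. If $\tilde w\in\cL(R,M)$ and $\tilde w\le w$ on $B(x,\rho)$, where $\rho\ge(Rt(1+M))^{C_0}$, then the optimal process for $w$ satisfies $\E(\tilde w-w)(X_{s'})\le1$. In particular, $S_{s,s'}\tilde w(x)\le S_{s,s'}w(x)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero control costs at most $w(x)+M+CRt$. By \eqref{eq:L} and Young's inequality, any control costs at least $w(x)-M-CR^\gamma t+c\,\E\int|\alpha|^r$. This gives (i) and the first bound in (ii). The second follows from the inequalities of H\"older and Doob.

For (iii), use an almost optimal control for $x$ from the point $x+z$. By \eqref{eq:L} and (ii), the cost increases by at most $CR^\gamma t|z|$. For (iv), note that for $|y-x|>\rho$,
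\[
(\tilde w-w)(y)\le2M+2R|y-x|\le2(M+R)\rho^{1-r}|y-x|^r ,
\]
and apply (ii).
\end{proof}

\section{Regularization of the Hopf--Lax formula}\label{sec:reg}

No independence is used in this section. Section~\ref{sec:min} is deterministic and shows that $S_{0,t}$ almost commutes with minima. Section~\ref{sec:general} turns this into a bound on the homogenization error.

\subsection{Entropic regularization of a minimum of solutions}\label{sec:min}

Let $\pi_0$ be the uniform distribution on $\{1,\dots,n\}$. For $\tau>0$ and $a\in\R^n$, set
\[
\sm_\tau(a)=\min_{\pi}\Big\{\sum_i\pi_ia_i+\tau\,\mathrm{KL}(\pi|\pi_0)\Big\}=-\tau\log\Big(\frac1n\sum_ie^{-a_i/\tau}\Big).
\]
The minimum is over probability vectors and is attained at $\pi_i\propto e^{-a_i/\tau}$. Testing with a point mass gives
\begin{equation}\label{eq:smin}
\min_ia_i\le\sm_\tau(a)\le\min_ia_i+\tau\log n .
\end{equation}
These are the finite counterparts of the duality and approximation theorems of \cite[Section~3]{AIM}.

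\begin{theorem}[Minima are almost preserved]\label{th:min}
Set $m=\max\{2-\gamma,0\}$. Let $t\ge1$, let $g_1,\dots,g_n$ be $R$-Lipschitz, and write $V_i(s,\cdot)=S_{s,t}g_i$. Suppose that $|DV_i|\le K$ on $[0,t)\times B(x,\rho)$ for all $i$, where $K\ge1$ and $\rho\ge(Rt)^{C_0}$, with $C_0$ enlarged if necessary. Then
\[
0\le\min_iS_{0,t}g_i(x)-S_{0,t}\big(\min_ig_i\big)(x)\le CR^\gamma\sqrt{K^mt}\,\log(2n).
\]
\end{theorem}

When $\gamma\ge2$, the gradient bound plays no role. In the proof, the viscosity acting on $\sm_\tau$ creates a variance term. We absorb it by first multiplying the solutions by a factor slightly less than $1$.

\begin{proof}
The first inequality is monotonicity. Let $g=\min_ig_i$, normalized so that $g(x)=0$, and let $\kappa=\sqrt{K^m/t}$. If $\kappa>1/2$, the result follows from Lemma~\ref{lem:basic}(i). So assume that $\kappa\le1/2$.

We omit the variables $(s,y)$ in $H$ and $L$. Given $p$, let $v$ attain the supremum in $H((1-\kappa)p)=\sup_v\{-(1-\kappa)p\cdot v-L(v)\}$. Then $(1-\kappa)p$ is a maximizer in the definition of $L(v)$, so $L(v)\ge c|p|^\gamma-C$. Therefore
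\[
H((1-\kappa)p)\le(1-\kappa)H(p)-\kappa L(v)\le(1-\kappa)H(p)+\kappa(C-c|p|^\gamma).
\]
Thus $U_i=(1-\kappa)V_i$ satisfies $\cD U_i\le\kappa(C-c|DV_i|^\gamma)$. We fix this value of $c$, which we may take at most $1$.

Set $\tau=K^m/(c\kappa)\ge1$ and $U=\sm_\tau(U_1,\dots,U_n)$. With the weights $\pi_i\propto e^{-U_i/\tau}$, we have
\[
\partial_sU=\sum_i\pi_i\partial_sU_i,\qquad DU=\sum_i\pi_iDU_i,\qquad \Delta U=\sum_i\pi_i\Delta U_i-\frac1\tau\sum_i\pi_i|DU_i-DU|^2 .
\]
By convexity of $H$, and since $\nu\le1$,
\[
\cD U\le\sum_i\pi_i\Big(C\kappa-c\kappa|DV_i|^\gamma+\frac1\tau|DV_i|^2\Big).
\]
For $|p|\le K$ we have $|p|^2\le K^m(1+|p|^\gamma)$. Hence $\cD U\le C\kappa$ on $[0,t)\times B(x,\rho)$. Elsewhere, $\cD U\le C\kappa+(CR^\gamma t)^2$ by Lemma~\ref{lem:basic}(iii).

Let $X$ be the optimal process for $S_{0,t}g(x)$. It leaves $B(x,\rho)$ with probability at most $Ct^rR^\gamma\rho^{-r}$, so $\E\int_0^t\cD U(u,X_u)\,du\le C\kappa t+1$ when $C_0$ is large. It\^o's formula and the inequality $L(\alpha)+\alpha\cdot DU\ge-H(DU)$ give
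\[
U(0,x)\le\E\Big[\int_0^tL(u,X_u,\alpha_u)\,du+U(t,X_t)\Big]+C\kappa t+1 .
\]
Applying \eqref{eq:smin} on both sides, we get
\[
(1-\kappa)\min_iV_i(0,x)\le S_{0,t}g(x)-\kappa\,\E g(X_t)+\tau\log n+C\kappa t+1 .
\]
By Lemma~\ref{lem:basic}(i)--(ii), both $\min_iV_i(0,x)$ and $-\E g(X_t)$ are at most $CR^\gamma t$. Since $\kappa t=c\tau=\sqrt{K^mt}$, the result follows.
\end{proof}

We now split space into unit blocks and place a cone $q_y(x)=R|x-y|$ at each lattice point $y$. The solutions $S_{0,t}q_y$ serve as point sources.

\begin{corollary}[Approximate Hopf--Lax formula]\label{cor:HL}
Let $t\ge1$, $K\ge1$, $\rho\ge(Rt)^{C_0}$ and $Y=\Z^d\cap B(x,\rho+\sqrt d)$. Suppose that $|DS_{s,t}q_y|\le K$ on $B(x,\rho)$ for all $s\in[0,t)$ and $y\in Y$. Then, for every $R$-Lipschitz $g$,
\[
0\le\min_{y\in Y}\{g(y)+S_{0,t}q_y(x)\}-S_{0,t}g(x)\le CR^\gamma\sqrt{K^mt}\,\log\rho .
\]
\end{corollary}

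\begin{proof}
The function $\tilde g=\min_{y\in Y}\{g(y)+q_y\}$ is $R$-Lipschitz. It satisfies $\tilde g\ge g$ everywhere and $\tilde g\le g+2R\sqrt d$ on $B(x,\rho)$. By Lemma~\ref{lem:basic}(iv), $0\le S_{0,t}\tilde g(x)-S_{0,t}g(x)\le CR$. Apply Theorem~\ref{th:min} to $\tilde g$, with $n=|Y|\le(C\rho)^d$.
\end{proof}

\subsection{From fluctuations to homogenization}\label{sec:general}

We call a triple $(R,t,N)$ \emph{admissible} if $R\ge2$, $t\ge1$ and $N\ge\max\{R,t,3\}$. For such a triple, $A\lesssim B$ means $A\le(R\log N)^CB$, and \emph{w.h.p.}\ means on an event of probability at least $1-1/N$. Replacing $N$ by $N^C$ changes only the exponent in $\lesssim$. So an estimate that holds w.h.p.\ on $B_N$, for all admissible triples, also holds on $B_{N^C}$, for $N^C$ instances at once, outside an event of probability $N^{-C}$. We use this without further comment.

Define the averaged operator $T_tg=\EE S_{0,t}g$. It is monotone, and it commutes with translations and with the addition of constants. It therefore preserves Lipschitz constants.

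\begin{theorem}[Fluctuations control the error]\label{th:general}
Let $\theta\in[0,1)$ and $a=(1+\theta)/2$. Suppose that for every admissible triple and every deterministic $R$-Lipschitz $g$, w.h.p.,
\begin{equation}\label{eq:F}\tag{F$_\theta$}
|S_{0,t}g(0)-T_tg(0)|\lesssim t^a\qquad\text{and}\qquad|DS_{s,t}g(x)|\lesssim t^\theta\quad\text{on }[0,t)\times B_N .
\end{equation}
Then there is a deterministic convex $\bar H$, obeying the bounds of Assumption~\ref{as:1}(i), such that w.h.p., for all $R$-Lipschitz $g$ simultaneously,
\[
|S_{s,t}g(x)-\bar S_{t-s}g(x)|\lesssim t^a\qquad\text{on }[0,t]\times B_N .
\]
The constants depend also on $\theta$ and on the exponent implicit in \eqref{eq:F}. The function $\bar H$ does not.
\end{theorem}

\begin{proof}
Write $\delta(t)=(R\log(3Rt))^Ct^a$ for $t\ge1$ and $\delta(t)=\delta(1)$ for $t\le1$, where $C$ may grow from line to line. By stationarity, Lemma~\ref{lem:basic}(iii) and a union bound over a fine grid, the first bound in \eqref{eq:F} holds w.h.p.\ on all of $B_N$. For $t\le1$, we have $|S_{0,t}g-T_tg|\le CR^\gamma$ surely.

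\smallskip\noindent\emph{Step 1: $T$ is almost a semigroup.} We claim that for $R$-Lipschitz $g$ and $s,t\ge0$,
\begin{equation}\label{eq:semi}
|T_{t+s}g-T_tT_sg|\le\delta(t+s).
\end{equation}
By translation, it suffices to consider the origin. Take $N=(3R(1+t+s))^C$. With positive probability, the three quantities
\[
\sup_{B_N}|S_{t,t+s}g-T_sg|,\qquad|S_{0,t}T_sg(0)-T_tT_sg(0)|,\qquad|S_{0,t+s}g(0)-T_{t+s}g(0)|
\]
are all at most $\delta(t+s)$. Since $S_{0,t+s}=S_{0,t}S_{t,t+s}$, Lemma~\ref{lem:basic}(iv) gives \eqref{eq:semi}.

\smallskip\noindent\emph{Step 2: linear data.} Let $g_p(x)=p\cdot x$ with $|p|\le R$. Then $T_tg_p=g_p+\varphi_p(t)$, where $\varphi_p(t)=T_tg_p(0)$. By \eqref{eq:semi}, $\varphi_p$ is additive up to the error $\delta$. Since $a<1$, the sequence $2^{-j}\varphi_p(2^jt)$ converges, and its limit is within $\delta(t)$ of $\varphi_p(t)$. This limit is additive and locally bounded in $t$, hence linear. We write it $-t\bar H(p)$, so that
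\begin{equation}\label{eq:lin}
|\varphi_p(t)+t\bar H(p)|\le\delta(t).
\end{equation}
The function $\bar H$ is convex because $S_{0,t}$ is concave. Its growth bounds follow by comparison with affine sub- and supersolutions.

\smallskip\noindent\emph{Step 3: cones, lower bound.} Set $\mu_t=T_tq_0$ and $\bar\mu_t=\bar S_tq_0$. By \eqref{eq:HL} and the minimax theorem,
\[
\bar\mu_t(z)=\max_{|p|\le R}\{p\cdot z-t\bar H(p)\},
\]
which is sublinear in $(t,z)$. Since $q_0\ge g_p$ for $|p|\le R$, \eqref{eq:lin} gives
\begin{equation}\label{eq:conelow}
\mu_t\ge\bar\mu_t-\delta(t).
\end{equation}
Now take $\rho=N^{2C_0}$ and apply \eqref{eq:F} to every cone $q_y$ with $y\in\Z^d\cap B_{N^C}$. W.h.p., for all these $y$,
\begin{equation}\label{eq:coneconc}
|S_{0,t}q_y(x)-\mu_t(x-y)|\lesssim t^a\qquad(x\in B_N),
\end{equation}
and Corollary~\ref{cor:HL} applies at every $x\in B_N$ with $K\lesssim t^\theta$. As $m\le1$, it follows that on this event, for all $R$-Lipschitz $g$,
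\begin{equation}\label{eq:HLlow}
\inf_{y\in\R^d}\{g(y)+\mu_t(x-y)\}-S_{0,t}g(x)\lesssim t^a\qquad(x\in B_N).
\end{equation}

\smallskip\noindent\emph{Step 4: cones, upper bound.} Take $g=g_p$, $x=0$ and $N=\max\{R,t,3\}$. With positive probability, \eqref{eq:HLlow} holds together with \eqref{eq:F} for $g_p$. Combining with \eqref{eq:lin}, we obtain the deterministic inequality
\[
\inf_z\{\mu_t(z)-p\cdot z\}\le-t\bar H(p)+\delta(t)\qquad(|p|\le R,\ t\ge1).
\]
Since $\mu_t$ is $R$-Lipschitz, only these slopes contribute to its convex envelope $\mu_t^{**}$. Hence $\mu_t^{**}\le\bar\mu_t+\delta(t)$. Also $\mu_s\le\mu_s(z')+q_{z'}$, so \eqref{eq:semi} yields
\begin{equation}\label{eq:sub}
\mu_{t+s}(z+z')\le\mu_t(z)+\mu_s(z')+\delta(t+s).
\end{equation}

Let $\Delta(t)=\sup_{t'\le t}\sup_z(\mu_{t'}-\bar\mu_{t'})(z)$. This is at most $CR^\gamma(1+t)$. Let $n=2(d+1)$, $t\ge n$, $s=t/n$ and $z\in\R^d$. By Carath\'eodory's theorem \cite[Cor.~17.1.5]{Roc}, there are points $z_0,\dots,z_d$ and convex weights $\lambda_i$ such that
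\[
\sum_i\lambda_iz_i=\frac zn,\qquad\sum_i\lambda_i\mu_s(z_i)\le\bar\mu_s\Big(\frac zn\Big)+\delta(t).
\]
Write $n\lambda_i=n_i+f_i$ with $n_i$ an integer and $0\le f_i<1$. Put $f=\sum_if_i$ and $z'=\sum_if_iz_i$. Then $fs\le t/2$, so sublinearity and \eqref{eq:conelow} give
\[
\mu_{fs}(z')\le\sum_if_i\bar\mu_s(z_i)+\Delta(t/2)\le\sum_if_i\mu_s(z_i)+\Delta(t/2)+\delta(t).
\]
Using \eqref{eq:sub} at most $n$ times,
\[
\mu_t(z)\le\sum_in_i\mu_s(z_i)+\mu_{fs}(z')+\delta(t)\le\bar\mu_t(z)+\Delta(t/2)+\delta(t).
\]
Thus $\Delta(t)\le\Delta(t/2)+\delta(t)$. Summing the geometric series gives $\mu_t\le\bar\mu_t+\delta(t)$.

\smallskip\noindent\emph{Step 5: general data.} Work on the event of Step 3, and let $x\in B_N$. For every $y$,
\[
g(y)+\bar\mu_t(x-y)=\bar S_t(g(y)+q_y)(x)\ge\bar S_tg(x).
\]
So \eqref{eq:conelow} and \eqref{eq:HLlow} give $\bar S_tg(x)-S_{0,t}g(x)\lesssim t^a$. Conversely, let $y$ be a minimizer in \eqref{eq:HL}. Then $|y-x|\le CR^{\gamma-1}t$ and $g(y)+\bar\mu_t(x-y)\le\bar S_tg(x)$. If $y'$ is a nearest lattice point to $y$, then $S_{0,t}g(x)\le g(y')+S_{0,t}q_{y'}(x)$. By \eqref{eq:coneconc} and Step 4, $S_{0,t}g(x)-\bar S_tg(x)\lesssim t^a$.

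This proves the theorem for $s=0$. By stationarity, w.h.p.\ the same bound holds on $B_{N^C}$ for each interval $[t-k,t]$ with $k\le t$ an integer. Given $s$, take $k=\lfloor t-s\rfloor$. By Lemma~\ref{lem:basic}(iv), $|S_{s,t}g-S_{s,t-k}\bar S_kg|\lesssim t^a$ on $B_N$. Finally, both $S_{s,t-k}\bar S_kg$ and $\bar S_{t-s}g$ are within $CR^\gamma$ of $\bar S_kg$.
\end{proof}

\section{Media with short-range dependence}\label{sec:rate}

We now verify (F$_0$) in two classes of media. Section~\ref{sec:result} states the resulting rate, and Section~\ref{sec:proof} proves it.

\subsection{The homogenization error}\label{sec:result}

\begin{assumption}[Dynamic media]\label{as:dyn}
For every $s$, the restrictions of $H$ to times in $(-\infty,s]$ and to times in $[s+1,\infty)$ are independent.
\end{assumption}

\begin{assumption}[Static media]\label{as:stat}\hfill
\begin{enumerate}[label=(\roman*)]
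\item $H$ does not depend on $s$, $\gamma\le2$, and $\Lambda^{-1}|p|^\gamma\le H(x,p)\le\Lambda|p|^\gamma$;
\item there are independent random elements $(\omega_z)_{z\in\Z^d}$ such that $H(x,\cdot)$ is a function of $(\omega_z)_{|z-x|\le\Lambda}$.
\end{enumerate}
\end{assumption}

Assumption~\ref{as:dyn} requires no decorrelation in space. Assumption~\ref{as:stat} covers, for instance, $H=b(x)|p|^2$, where $b$ is a Lipschitz local functional of a Poisson process, bounded above and away from zero.

\begin{theorem}[Optimal rate of homogenization]\label{th:main}
Let Assumption~\ref{as:1} hold, together with Assumption~\ref{as:dyn} or Assumption~\ref{as:stat}. There are a deterministic convex $\bar H$ and a constant $C=C(d,\gamma,\Lambda)$ with the following property. For all $\eps\in(0,1]$, $R\ge2$ and $N\ge\max\{R,1/\eps,3\}$, with probability at least $1-1/N$,
\[
\sup_{[0,1]\times B_N}|u^\eps-\bar u|\le(R\log N)^C\sqrt\eps\qquad\text{for all $R$-Lipschitz }g .
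\]
\end{theorem}

Taking $N$ to be a power of $1/\eps$ gives the rate announced in the introduction. The constant is independent of the viscosity $\nu\in(0,1]$.

\begin{remark}[The exponent is optimal]\label{rem:sharp}
Let $b=2^\gamma-1$ and $H(p)=\max\{|p|^\gamma,\,1+b(p_1-1)\}$. For a suitable $\Lambda$, this Hamiltonian satisfies Assumptions~\ref{as:1} and~\ref{as:dyn}, and also Assumption~\ref{as:stat} if $\gamma\le2$. Here $\bar H=H$, and $H$ is affine on the segment $[e_1,2e_1]$. For $g(x)=\min\{x_1,2x_1\}$, equation \eqref{eq:HJ} is therefore a heat equation with constant drift. Solving it gives
\[
\bar u(0,be_1)-u^\eps(0,be_1)=\sqrt{\nu\eps/\pi}.
\]
The same example shows that the factor $\sqrt t$ in Theorem~\ref{th:min} is needed.

In dynamic media, randomness alone also forces this exponent. Take $g=0$ and $H=|p|^\gamma+f(s)$, where $f(s)=\int_s^{s+1/2}\sin(\mathsf B_{u+1/2}-\mathsf B_u)\,du$ for a two-sided Brownian motion $\mathsf B$. Then $(u^\eps-\bar u)(0,x)=-\eps\int_0^{1/\eps}f$. The process $f$ is centered, has range of dependence $1$, and has non-negative correlations. By the central limit theorem, the error is of exact order $\sqrt\eps$.
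\end{remark}

\subsection{Proof of the homogenization theorem}\label{sec:proof}

We prove a version in microscopic variables that includes a gradient bound. Theorem~\ref{th:main} is derived from it at the end of the section.

\begin{theorem}[Extended homogenization theorem]\label{th:ext}
Under the assumptions of Theorem~\ref{th:main}, for every admissible triple, w.h.p., for all $R$-Lipschitz $g$,
\[
|S_{s,t}g(x)-\bar S_{t-s}g(x)|\lesssim\sqrt t\qquad\text{and}\qquad|DS_{s,t}g(x)|\lesssim1\qquad\text{on }[0,t)\times B_N .
\]
\end{theorem}

The proof uses five lemmas. Lemma~\ref{lem:conc} bounds fluctuations in terms of the influence of each piece of the medium, and Lemma~\ref{lem:energy} studies the energy of the optimal control, which bounds these influences. Lemma~\ref{lem:static} then settles the static case. In the dynamic case, Lemma~\ref{lem:dyn} first gives a weak rate, and Lemma~\ref{lem:boot} uses this rate to improve the energy bound.

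\begin{lemma}[Concentration]\label{lem:conc}
Let $(\cF_k)_{k\ge0}$ be a filtration, with conditional expectations $\EE_k$. Let $Z$ be bounded and $\cF_\infty$-measurable, with $\EE_0Z=\EE Z$. Let $(D_k)_{k\ge1}$ be non-negative random variables such that
\[
\sum_kD_k\le M\qquad\text{and}\qquad\EE_k(Z+D_k)=\EE_{k-1}(Z+D_k).
\]
If $b>0$, $N\ge3$ and $\PP(\sup_kD_k>b)\le1/(4MN)$, then $|Z-\EE Z|\le1+C\sqrt{bM}\log N$ with probability at least $1-1/N$.
\end{lemma}

\begin{proof}
We may assume that $b\le M$. We have $\EE Z-Z=\sum_k(\EE_k-\EE_{k-1})D_k$. Let $\tilde D_k=\min\{D_k,b\}$ and $\Xi=\sum_k(\EE_k-\EE_{k-1})\tilde D_k$. The difference $\EE Z-Z-\Xi$ has $L^1$ norm at most $2M\,\PP(\sup_kD_k>b)$. It therefore exceeds $1$ in absolute value with probability at most $1/(2N)$.

Let $a_k=\EE_{k-1}\tilde D_k$ and $A=\sum_ka_k$. The $k$th increment of $\Xi$ is bounded by $b$ and has conditional variance at most $ba_k$. Since $e^x\le1+x+x^2$ for $|x|\le1$,
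\[
\EE\exp(\lambda\Xi-\lambda^2bA)\le1\qquad(|\lambda|\le1/b).
\]
Moreover, $\EE_{j-1}\sum_{k\ge j}a_k\le M$ for all $j$. Conditioning successively in $A^n\le n!\sum_{k_1\le\dots\le k_n}a_{k_1}\cdots a_{k_n}$ gives $\EE A^n\le n!M^n$, and so $\EE e^{A/(2M)}\le2$. With $\lambda=\pm(2bM)^{-1/2}$, the Cauchy--Schwarz inequality yields $\EE e^{\lambda\Xi/2}\le\sqrt2$. Markov's inequality concludes.
\end{proof}

Given $V(s,\cdot)=S_{s,t}w$, define the energy of the optimal control started from $(s,x)$ by
\[
e(s,x;h)=\E\int_s^{s+h}(1+|\alpha_u|^r)\,du\qquad(0<h\le t-s).
\]

\begin{lemma}[Energy estimates]\label{lem:energy}
There is $\beta=\beta(d,\gamma,\Lambda)\in(0,1)$ such that, for every Lipschitz $w$ and $0<h\le\ell\le t-s$:
\begin{enumerate}[label=(\alph*)]
\item $V(s,x+z)-V(s,x)\le Ce(s,x;h)+C|z|^rh^{1-r}$;
\item $|DV(s,x)|\le Ce(s,x;1)$ if $t-s\ge1$;
\item $e(s,x;h)\le C(h/\ell)^\beta e(s,x;\ell)$.
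\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be the optimal control from $(s,x)$. Starting from $x+z$, the control $\alpha-z/h$ meets the optimal process at time $s+h$. The growth bounds in \eqref{eq:L} give (a). For $h=1$ and $|z|\le1$, the Lipschitz bound in \eqref{eq:L} gives $V(s,x+z)-V(s,x)\le C|z|e(s,x;1)$, which proves (b).

For (c), let $b\ge1$ with $(b+1)h\le t-s$, and write $e_1=e(s,x;h)$ and $e_2=e(s,x;(b+1)h)$. Let $Y=\int_s^{s+h}\alpha$, so that $\E|Y|^r\le h^{r-1}e_1$. Consider the control equal to $0$ on $[s,s+h]$ and to $\alpha+Y/(bh)$ on $[s+h,s+(b+1)h]$. It is adapted and has the same endpoint as $\alpha$. Optimality of $\alpha$ gives
\[
ce_2-C(b+1)h\le C(e_2-e_1)+Cb^{1-r}e_1 ,
\]
with constants independent of $b$. Note that $bh\le e_2-e_1$ and $e_1\le e_2$. Fixing $b$ large, we obtain $e_1\le C(e_2-e_1)$, that is, $e_1\le\frac C{1+C}e_2$. Iterating proves (c).
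\end{proof}

\begin{lemma}[Static media]\label{lem:static}
Under Assumption~\ref{as:stat}, $|DS_{s,t}g|\le CR^\gamma$ for every $R$-Lipschitz $g$, and {\rm(F$_0$)} holds.
\end{lemma}

\begin{proof}
Here $c|v|^r\le L\le C|v|^r$ and $r\ge2$. Let $V(s,\cdot)=S_{s,t}g$ and $K=1+\sup_{[0,t)\times\R^d}|DV|$, which is finite.

\smallskip\noindent\emph{Step 1: steering to a point.} Let $s<s'\le t$, $x,z\in\R^d$ and $\eta\in(0,1]$. From $(s,x)$, use the control
\[
\alpha_u=\frac{z-x}{s'-s}-\frac{Y_u}{s'-u+\eta},\qquad Y_u=X_u-x-\frac{u-s}{s'-s}(z-x).
\]
Then $Y_u=(s'-u+\eta)\int_s^u(s'-u'+\eta)^{-1}\sqrt{2\nu}\,dW_{u'}$ is a centered Gaussian vector, with variance at most $2(s'-u+\eta)$ in each coordinate. Hence
\begin{equation}\label{eq:steer}
V(s,x)\le V(s',z)+\frac{C|x-z|^r}{(s'-s)^{r-1}}+C\int_0^{s'-s}\frac{du}{(u+\eta)^{r/2}}+CK\sqrt\eta .
\end{equation}

\smallskip\noindent\emph{Step 2: the gradient bound.} Since $H$ does not depend on time, Lemma~\ref{lem:basic}(i) gives $|V(s,\cdot)-V(s+1,\cdot)|\le CR^\gamma$. So \eqref{eq:steer} with $s'=s+1$ yields, for $s\le t-1$,
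\[
V(s,x)-V(s,z)\le C|x-z|^r+M,\qquad M=C(R^\gamma+\eta^{-r/2}+K\sqrt\eta).
\]
Cutting segments into pieces of length at most $M^{1/r}$, we get $V(s,\cdot)\in\cL(CM^{1/\gamma},CM)$. For $s\le t-2$, Lemma~\ref{lem:basic}(ii) on $[s,s+1]$ and Lemma~\ref{lem:energy}(b) then give $|DV(s,x)|\le CM$. For $s>t-2$, the same bound follows from Lemma~\ref{lem:basic}(iii). Thus $K\le CM$, and a small fixed $\eta$ gives $K\le CR^\gamma$.

\smallskip\noindent\emph{Step 3: the energy spent near a point.} Fix $z$, and let $V^*(s)=\max_{0\le u\le s}V(u,z)$. By \eqref{eq:steer} with $x=z$ and $\eta=1$,
\[
0\le V^*(s)-V(s,z)\le\Gamma:=C(R^\gamma+\log(1+t)).
\]
Let $X$ be the optimal process from $(0,0)$, and set $\zeta_s=V(s,X_s)-V^*(s)$. Then
\[
d\zeta=-L\,ds-dV^*+\sqrt{2\nu}\,DV\cdot dW,\qquad dV^*\ge0 .
\]
Along this process, $\Lambda^{-1}|DV|^\gamma\le H=-\alpha\cdot DV-L\le|\alpha||DV|$. Since $\gamma\le2$, this implies $|DV|^2\le CK|\alpha|^r$. Let $F(y)=\arctan(\kappa y)$ with $\kappa=c_1/(K+\Gamma)$ and $c_1$ a small constant. As $|F''|\le\kappa F'$ and $|F|\le\pi/2$, It\^o's formula gives
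\[
\pi\ge\E\int_0^tF'(\zeta)\big(L-\kappa|DV|^2\big)\,ds\ge c\,\E\int_0^tF'(\zeta)|\alpha|^r\,ds .
\]
When $|X_s-z|\le2\Lambda$, we have $|\zeta_s|\le\Gamma+2\Lambda K$, and so $F'(\zeta_s)\ge\kappa/2$. Therefore
\begin{equation}\label{eq:cell}
\E\int_0^t\mathbf 1_{\{|X_s-z|\le2\Lambda\}}|\alpha_s|^r\,ds\le C(K+\Gamma)\lesssim1 .
\end{equation}

\smallskip\noindent\emph{Step 4: fluctuations.} Enumerate $\Z^d=\{z_1,z_2,\dots\}$, and let $\cF_k=\sigma(\omega_{z_1},\dots,\omega_{z_k})$ and $Z=V(0,0)$. Let $\chi_k$ be a continuous cutoff, equal to $1$ on $B(z_k,\Lambda)$ and supported in $B(z_k,2\Lambda)$. Define $Z+D_k$ as the value obtained by replacing $L$ with $(1-\chi_k)L+\chi_kC|v|^r\ge L$. This value does not depend on $\omega_{z_k}$. Testing it with the optimal control for $Z$ shows that $D_k\ge0$ is at most $C$ times the left-hand side of \eqref{eq:cell} for $z=z_k$. Thus $D_k\lesssim1$, and $\sum_kD_k\le CR^\gamma t$ by Lemma~\ref{lem:basic}(ii). Lemma~\ref{lem:conc} gives $|Z-\EE Z|\lesssim\sqrt t$ w.h.p.
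\end{proof}

We turn to dynamic media, where Step 2 above is not available. For $R$-Lipschitz terminal data, write $e(s,x)=e(s,x;\min\{1,t-s\})$. Lemmas~\ref{lem:basic} and~\ref{lem:energy} give
\begin{equation}\label{eq:e}
|DV(s,x)|\le C\big(R^\gamma+e(s,x)\big),\qquad e(s,x)\le CR^\gamma t^{1-\beta}\qquad\text{on }[0,t)\times\R^d .
\end{equation}

\begin{lemma}[Dynamic media: fluctuations]\label{lem:dyn}
Let Assumption~\ref{as:dyn} hold, and let $\theta\in[0,1)$. Suppose that for every admissible triple and every $R$-Lipschitz $g$, w.h.p., $e\lesssim t^\theta$ on $[0,t)\times B_N$. Then \eqref{eq:F} holds. In particular, {\rm(F$_{1-\beta}$)} holds.
\end{lemma}

\begin{proof}
The gradient bound follows from \eqref{eq:e}. Let $Z=S_{0,t}g(0)$, and let $\cF_k$ be generated by the medium up to time $k-1$. Then $Z$ is independent of $\cF_0$. Define $Z+D_k$ as the value obtained by replacing $L$ with $C(1+|v|^r)\ge L$ on the time interval $I_k=[k-2,k]\cap[0,t]$. This value is a function of the medium before time $k-2$, which is $\cF_{k-1}$-measurable, and of the medium after time $k$, which is independent of $\cF_k$. Hence $\EE_k(Z+D_k)=\EE_{k-1}(Z+D_k)$.

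Testing with the optimal control for $Z$ gives
\[
0\le D_k\le C\,\E\int_{I_k}(1+|\alpha_u|^r)\,du ,
\]
so $\sum_kD_k\le CR^\gamma t$. By the Markov property, the right-hand side is bounded by two terms of the form $C\,\E e(s,X_s)$. Outside an event of probability $N^{-C}$, we have $e\lesssim t^\theta$ on $[0,t)\times B_{N^C}$. By Lemma~\ref{lem:basic}(ii) and \eqref{eq:e}, the trajectories that leave this ball contribute at most $1$ to each term. So $\sup_kD_k\lesssim t^\theta$ outside that event, and Lemma~\ref{lem:conc} applies. The last assertion follows from \eqref{eq:e}.
\end{proof}

By Theorem~\ref{th:general}, homogenization thus holds with error $t^{1-\beta/2}$. The homogenized equation preserves Lipschitz bounds, and we now transfer this property to the solution, down to logarithmic scales.

\begin{lemma}[Dynamic media: improved energy bound]\label{lem:boot}
Under Assumption~\ref{as:dyn}, w.h.p., for all $R$-Lipschitz $g$ simultaneously, $e\lesssim1$ on $[0,t)\times B_N$.
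\end{lemma}

\begin{proof}
Let $C_2\ge1$ be the exponent implicit in the conclusion of Theorem~\ref{th:general} for $\theta=1-\beta$. Set $\eta=\beta/(4C_2)$ and $\sigma=\beta\eta/2$.

\smallskip\noindent\emph{Step 1: a deterministic smoothing step.} Let $K\ge2$ and $\ell\ge1$, and let $w$ be a Lipschitz function within $\ell$ of a $K$-Lipschitz function $\phi$. We claim that $w_1=S_{s,s+\ell}w$ is within $CK^\gamma\ell^{1-2\sigma}$ of a function $\psi$ such that
\begin{equation}\label{eq:psi}
\psi\text{ is }CK^\gamma\ell^\eta\text{-Lipschitz}\qquad\text{and}\qquad\bar S_\ell\psi\text{ is }C_1K\text{-Lipschitz},
\end{equation}
where $C_1=C_1(d,\gamma,\Lambda)\ge1$.

By Lemma~\ref{lem:basic}(ii), the total energy for the data $w$ is at most $CK^\gamma\ell$. Take $h=\ell^{1-\eta}$ in Lemma~\ref{lem:energy}(a) and (c). For $|z|\le h$, we get
\[
w_1(x+z)-w_1(x)\le M_1:=CK^\gamma\ell^{1-2\sigma}.
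\]
So $w_1\in\cL(M_1/h,M_1)$, which provides $\psi$ with the first property in \eqref{eq:psi}. By Lemma~\ref{lem:basic}(i), $|\psi-\phi|\le CK^\gamma\ell$. If $y=x+\ell v$ is a minimizer in the formula for $\bar S_\ell\psi(x)$, comparison with $y=x$ gives $c|v|^r\le K|v|+CK^\gamma$. Hence $|v|\le CK^{\gamma-1}$. By convexity and its growth bounds, $\bar L$ is $CK$-Lipschitz on $B(v,1)$. This gives the second property.

\smallskip\noindent\emph{Step 2: the good event.} Set
\[
J_*=2+\Big\lceil\frac{\log\log_2N}{\log(1+\sigma)}\Big\rceil,\qquad R_*=C_1^{J_*}R ,
\]
so that $R_*\lesssim1$. Choose $\rho=N^C$ large enough for Lemma~\ref{lem:basic}(iv) to apply to $\cL(R_*,CR^\gamma t)$ on time intervals of length at most $t$. By Theorem~\ref{th:general}, stationarity and a union bound, w.h.p.
\begin{equation}\label{eq:good}
|S_{t-k,t-k'}\psi-\bar S_{k-k'}\psi|\le(CK\log N)^{C_2}(k-k')^{1-\beta/2}\qquad\text{on }B_{(J_*+2)\rho},
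\end{equation}
for all integers $0\le k'<k\le t$, all $K\in[2,CR_*^\gamma t]$ and all $K$-Lipschitz $\psi$. We work on this event.

Let $\ell_0=\lceil(R_*\log N)^{C_3}\rceil\lesssim1$, with $C_3$ a large constant. If $\ell_0>t$, the lemma follows from \eqref{eq:e}. So assume that $\ell_0\le t$. Write $V_k=S_{t-k,t}g$, and let $\ell\ge\ell_0$ and $k$ be integers with $2\ell\le k\le t$. For $2\le K\le R_*$ and $\rho'\le(J_*+2)\rho$, we claim:
\begin{equation}\label{eq:step}
\begin{gathered}
\text{if $V_{k-2\ell}$ is within $\ell$ of a $K$-Lipschitz function on $B_{\rho'+\rho}$,}\\
\text{then $V_k$ is within $\ell^{1-\sigma}$ of a $C_1K$-Lipschitz function on $B_{\rho'}$.}
\end{gathered}
\end{equation}
Indeed, let $\phi$ be the $K$-Lipschitz function, and let $w$ be $V_{k-2\ell}$ truncated to lie between $\phi-\ell$ and $\phi+\ell$. By Lemma~\ref{lem:basic}(iv), $|V_k-S_{t-k,t-k+2\ell}w|\le1$ on $B_{\rho'}$. Apply Step 1 on $[t-k+\ell,t-k+2\ell]$, and then \eqref{eq:good} on $[t-k,t-k+\ell]$. On $B_{\rho'}$, this gives
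\[
|V_k-\bar S_\ell\psi|\le1+CK^\gamma\ell^{1-2\sigma}+(CK^\gamma\ell^\eta\log N)^{C_2}\ell^{1-\beta/2}\le(R_*\log N)^C\ell^{1-2\sigma}.
\]
The last expression is at most $\ell^{1-\sigma}$ when $C_3$ is large, and \eqref{eq:step} follows.

\smallskip\noindent\emph{Step 3: iteration.} Define $\ell_{j+1}=\lfloor\ell_j^{1/(1-\sigma)}\rfloor$. For $C_3$ large, $\ell_j^{1+\sigma}\le\ell_{j+1}$ and $\ell_{j+1}^{1-\sigma}\le\ell_j$. Fix an integer $k\in[0,t]$, and set $k_0=k$ and $k_{j+1}=k_j-2\ell_j$. Stop at the first index $J$ with $k_J<2\ell_J$. Since $\ell_j\ge2^{(1+\sigma)^j}$ and $t\le N$, we have $J\le J_*$.

By \eqref{eq:good}, $V_{k_J}$ is within $\ell_J^{1-\sigma}$ of the $R$-Lipschitz function $\bar S_{k_J}g$ on $B_{(J+2)\rho}$. By \eqref{eq:step} and descending induction, $V_{k_j}$ is within $\ell_j^{1-\sigma}$ of a $C_1^{J-j}R$-Lipschitz function on $B_{(j+2)\rho}$. In particular, $V_k$ is within $\ell_0$ of an $R_*$-Lipschitz function on $B_{2\rho}$.

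\smallskip\noindent\emph{Step 4: the energy.} Let $x\in B_N$. If $t-s<1$, then $e(s,x)\le CR^\gamma$ by Lemma~\ref{lem:basic}(ii). Otherwise, choose an integer $k\ge0$ with $1\le t-k-s<2$. Truncating as in Step 2, we find $w\in\cL(R_*,2\ell_0)$ that coincides with $V_k$ on $B(x,\rho)$. Apply Lemma~\ref{lem:basic}(iv) in both directions. It shows that the optimal control for the data $V_k$ on $[s,t-k]$ is within $2$ of optimal for the data $w$. By Lemma~\ref{lem:basic}(ii), $e(s,x)\le C(\ell_0+R_*^\gamma)\lesssim1$.
\end{proof}

We can now prove the extended theorem, and then the main one.

\begin{proof}[Proof of Theorem~\ref{th:ext}]
In static media, Lemma~\ref{lem:static} gives the gradient bound and (F$_0$). In dynamic media, Lemma~\ref{lem:boot} gives the gradient bound through \eqref{eq:e}, and gives (F$_0$) through Lemma~\ref{lem:dyn}. In both cases, Theorem~\ref{th:general} with $\theta=0$ concludes.
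\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The function $g_\eps=\eps^{-1}g(\eps\,\cdot)$ is $R$-Lipschitz, and
\[
u^\eps(s,x)=\eps\,S_{s/\eps,1/\eps}\,g_\eps(x/\eps),\qquad\bar u(s,x)=\eps\,\bar S_{(1-s)/\eps}\,g_\eps(x/\eps).
\]
Apply Theorem~\ref{th:ext} to the triple $(R,1/\eps,N^2)$.
\end{proof}

\section{Conclusion, perspectives}

Entropic regularization gives viscous equations a Hopf--Lax formula that is accurate to order $\sqrt t$, up to logarithms. Combined with fluctuation estimates, it determines the optimal exponent of stochastic homogenization for two classes of convex Hamiltonians.

Several questions remain. We have not identified the best power of the logarithm. Our proofs use a constant diffusion matrix and, in static media, the condition $\gamma\le2$ and an underlying product structure. Finally, the exponent $1/2$ is optimal over each class as a whole. For strictly convex Hamiltonians that decorrelate in both space and time, KPZ scaling \cite{BK} predicts a faster rate, which our method does not reach.

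\begin{thebibliography}{99}\small
\bibitem{Ale93} K.~S. Alexander. A note on some rates of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{Ale97} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{AZ} K.~S. Alexander and N.~Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{AC} S.~N. Armstrong and P.~Cardaliaguet. Quantitative stochastic homogenization of viscous Hamilton--Jacobi equations. \emph{Comm. Partial Differential Equations} 40, 2015.
\bibitem{ACS} S.~N. Armstrong, P.~Cardaliaguet and P.~E. Souganidis. Error estimates and convergence rates for the stochastic homogenization of Hamilton--Jacobi equations. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{AL} M.~Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
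\bibitem{AIM} W.~Azizian, F.~Iutzeler and J.~Malick. Regularization for Wasserstein distributionally robust optimization. \emph{ESAIM Control Optim. Calc. Var.} 29, 2023.
\bibitem{BK} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018.
\bibitem{CC} P.~Cannarsa and P.~Cardaliaguet. H\"older estimates in space-time for viscosity solutions of Hamilton--Jacobi equations. \emph{Comm. Pure Appl. Math.} 63, 2010.
\bibitem{CDPS} G.~Carlier, V.~Duval, G.~Peyr\'e and B.~Schmitzer. Convergence of entropic schemes for optimal transport and gradient flows. \emph{SIAM J. Math. Anal.} 49, 2017.
\bibitem{FS} W.~H. Fleming and H.~M. Soner. \emph{Controlled Markov Processes and Viscosity Solutions}. 2nd edition, Springer, 2006.
\bibitem{GJTZ} X.~Guo, W.~Jing, H.~V. Tran and Y.~P. Zhang. Quantification of ergodicity for Hamilton--Jacobi equations in a dynamic random environment. Preprint, 2026.
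\bibitem{JST} W.~Jing, P.~E. Souganidis and H.~V. Tran. Stochastic homogenization of viscous superquadratic Hamilton--Jacobi equations in dynamic random environment. \emph{Res. Math. Sci.} 4, 2017.
\bibitem{Kes} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{KRV} E.~Kosygina, F.~Rezakhanlou and S.~R.~S. Varadhan. Stochastic homogenization of Hamilton--Jacobi--Bellman equations. \emph{Comm. Pure Appl. Math.} 59, 2006.
\bibitem{KV} E.~Kosygina and S.~R.~S. Varadhan. Homogenization of Hamilton--Jacobi--Bellman equations with respect to time-space shifts in a stationary ergodic medium. \emph{Comm. Pure Appl. Math.} 61, 2008.
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. AMS, 1968.
\bibitem{LS} P.-L. Lions and P.~E. Souganidis. Homogenization of ``viscous'' Hamilton--Jacobi equations in stationary ergodic media. \emph{Comm. Partial Differential Equations} 30, 2005.
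\bibitem{LTY} Z.~Liu, H.~V. Tran and Y.~Yu. Sharp global and almost everywhere convergence rates for periodic homogenization of viscous quadratic Hamilton--Jacobi equations. arXiv:2604.19948, 2026.
\bibitem{QSTY} J.~Qian, T.~Sprekeler, H.~V. Tran and Y.~Yu. Optimal rate of convergence in periodic homogenization of viscous Hamilton--Jacobi equations. \emph{Multiscale Model. Simul.} 22, 2024.
\bibitem{Roc} R.~T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\bibitem{Ver} A.~Yu. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Math. USSR Sb.} 39, 1981.
\end{thebibliography}

\end{document}
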